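\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Spectrally rigid sets are dense]{Spectrally rigid sets of closed geodesics on a surface are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Otal and Croke proved that a negatively curved metric on a closed surface is determined by the marked lengths of all its closed geodesics. We show that a set of closed geodesics that misses an open subset of the unit tangent bundle never suffices, even if it comes arbitrarily close to every point of the surface. In fact, given any negatively curved metric, every nearby conformal class contains a smooth metric with the same lengths on that set. It follows that a finitely generated subgroup of the surface group determines the metric only if it has finite index, and that the non-filling curves do not determine the metric. It also follows that, for non-decreasing $F$, the curves whose self-intersection number is at most $F$ of their length determine the metric exactly when $F(l)$ is not $O(l)$.
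\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a closed orientable surface of genus at least 2, and let $\cC$ be the set of non-trivial free homotopy classes of unoriented closed curves on $S$. For a smooth negatively curved metric $g$, each $\gamma\in\cC$ contains a unique closed geodesic, whose length we denote by $\ell_g(\gamma)$. Otal and Croke showed that $\ell_g$ determines $g$ up to isometry \cite{Ot90,Cr90}.

A subset $\cH\subset\cC$ is \textbf{spectrally rigid} if any two negatively curved metrics whose lengths agree on $\cH$ have the same lengths on all of $\cC$. The problem of deciding which sets are spectrally rigid is discussed in \cite{CR23,Ca23,Ca26}, and many sufficient conditions are known. In this paper, we prove a necessary condition.

Fix a negatively curved metric $g$, and let $M$ be its unit tangent bundle. Let $\Lambda(\cH)\subset M$ be the closure of the set of vectors tangent, in either direction, to the geodesics of $\cH$. We say that $\cH$ is \textbf{dense} if $\Lambda(\cH)=M$. This does not depend on $g$, because the geodesic flows of any two negatively curved metrics are orbit equivalent. Closeness and convergence of metrics and maps always refer to the $C^\infty$ topology.

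\begin{theorem}\label{thm:main}
Every spectrally rigid set is dense. More precisely, let $g$ be any negatively curved metric, and suppose $\cH\subset\cC$ is not dense.
\begin{enumerate}
\item Every metric $g_1$ close enough to $g$ is conformal to a negatively curved metric $g'$ with $\ell_{g'}=\ell_g$ on $\cH$.
\item Let $\gamma_1,\dots,\gamma_N$ be distinct primitive classes whose tangent vectors do not lie in $\Lambda(\cH)$. For all small enough $s\in\R^N$, there is a negatively curved metric $g'$ conformal to $g$ with
\[
\ell_{g'}=\ell_g\ \text{ on }\cH,\qquad \ell_{g'}(\gamma_i)=e^{s_i}\ell_g(\gamma_i)\ \text{ for } i=1,\dots,N.
\]
\end{enumerate}
Moreover, $g'\to g$ as $g_1\to g$ in (1), and as $s\to0$ in (2).
\end{theorem}

Closed orbits are dense in $M$, so there are infinitely many classes to choose from in (2). Since $\ell_g$ takes countably many values, we get metrics that are not isometric to $g$ even if the marking is forgotten.

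The new metrics share much more with $g$ than a list of lengths. Let $\pr:M\to S$ be the projection, $\Phi_t$ the geodesic flow, $X$ its generator, and $\alpha$ the Liouville contact form. Let $\sigma(v)=-v$. A function or form on $M$ is \textbf{even} if $\sigma^*$ fixes it and \textbf{odd} if $\sigma^*$ changes its sign. It is \textbf{flat} on a set if it vanishes there together with all of its derivatives.

\begin{theorem}\label{thm:conj}
Let $\Lambda\subsetneq M$ be a closed set invariant under $\Phi_t$ and $\sigma$. For every even $a\in C^\infty(M)$ close enough to $0$, there are $\phi\in C^\infty(S)$ and a diffeomorphism $\Psi$ of $M$ such that
\[
\Psi^*\big(e^{a+\phi\circ\pr}\alpha\big)-\alpha
\]
is flat on $\Lambda$. Moreover, $\phi\to0$ and $\Psi\to\mathrm{id}$ as $a\to0$.
\end{theorem}

In particular, in part (1) of Theorem \ref{thm:main} the geodesic flows of $g$ and $g'$ are conjugate along $\Lambda(\cH)$ by a smooth diffeomorphism of $M$.

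As an application, we find how many self-intersections a family of curves needs in order to determine the metric. Write $i(\gamma,\gamma)$ for the least number of double points of a generic curve in the class $\gamma$. For a function $F:[0,\infty)\to[0,\infty)$, let
\[
\cC(F)=\{\gamma\in\cC\ |\ i(\gamma,\gamma)\le F(\ell_g(\gamma))\}.
\]

\begin{theorem}\label{thm:threshold}
Suppose $F$ is non-decreasing. Then $\cC(F)$ is spectrally rigid if and only if $\limsup_{l\to\infty}F(l)/l=\infty$. Furthermore, the set of all non-filling curves is not spectrally rigid.
\end{theorem}

\begin{rem}
Density is not sufficient for rigidity. Let $\iota$ be a reflection of a hyperbolic metric on $S$. The doubles of the arcs perpendicular at both ends to the fixed curves of $\iota$ form a dense set of $\iota$-invariant classes. Any negatively curved $g$ has the same lengths on this set as $\iota^*g$, while in general $\ell_g\ne\ell_{\iota^*g}$.
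\end{rem}

\subsection{Previous results for subsets of the length spectrum}
Known spectrally rigid sets include subgroups with full limit set \cite{Hao} and the curves in a fixed homology class \cite{GRH}. There are also criteria in terms of size, due to Sawyer \cite{Saw20}, Cantrell and Reyes \cite{CR23}, and Cantrell \cite{Ca26}. No lower bound on size is necessary, however, as Cantrell has constructed rigid sets with arbitrarily slow growth \cite{Ca23}.

In the other direction, the standard way to show that $\cH$ is not rigid is to find an open subset of $S$ that its geodesics avoid, and to change the metric there. By the theorem of Birman and Series \cite{BS85}, this applies to the simple closed curves. Cantrell uses it to give non-rigid sets of nearly full exponential growth \cite{Ca23}. We know of no earlier result that deforms a given metric when there is no such gap in $S$.

There are analogous results in finite dimensional settings. Duchin, Leininger and Rafi showed that a set of simple closed curves determines the flat metric of a quadratic differential exactly when it is dense among projective measured foliations \cite{DLR10}. Finitely generated subgroups of infinite index in a free group are not rigid for Outer space; see the references in \cite{Ca26}. Theorem \ref{thm:main} gives the Riemannian version of the latter statement.

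\begin{cor}
The classes represented by a finitely generated subgroup $H<\pi_1(S)$ form a spectrally rigid set if and only if $H$ has finite index.
\end{cor}
\begin{proof}
If $H$ has finite index, then every element of $\pi_1(S)$ has a positive power in $H$, so the lengths on $H$ determine all lengths. Otherwise $H$ is convex cocompact and its limit set is nowhere dense in the circle. The geodesics with both ends in the limit set then form a compact, nowhere dense subset of the unit tangent bundle of $\tilde S/H$. Its image under the covering map to $M$ is again compact and nowhere dense, so Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Contrast with the Birman--Series argument}
A proper closed invariant set need not leave any gap in $S$. To see this, let $g$ be hyperbolic, fix $v_0\in M$ and a large $T$, and let $\Lambda$ be the set of vectors whose orbits stay at least $e^{-2T}$ away from $\pm v_0$. Consider the circle of lines through a point $x$ of the hyperbolic plane. A lift of $v_0$ at distance $d$ from $x$ rules out a set of lines contained in an arc of length $O(e^{-2T-d})$. An arc of length $e^{-nT}$ meets only $O(T)$ of the arcs with $(n-1)T\le d<nT$, and each of these has length $O(e^{-(n+1)T})$. So it contains a closed arc of length $e^{-(n+1)T}$ that misses all of them. Intersecting nested arcs gives a line through $x$ that is never ruled out. Thus $\pr(\Lambda)=S$.

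We can close up long segments of these geodesics with a bounded amount of extra length \cite[Claim 2.3]{Sap16}. This gives a set $\cH$ whose geodesics come arbitrarily close to every point of $S$. Each of them comes within $\frac12e^{-2T}$ of $\pm v_0$ only during one interval of bounded length in its long period. So it cannot follow for long a fixed closed orbit through that neighborhood, and $\cH$ is not dense.

For such a set, every change of the metric meets geodesics whose lengths we have to preserve. The effects of the change must therefore cancel exactly along all of them.

\subsection{Reduction to contact forms}
We now deduce Theorem \ref{thm:main} from Theorem \ref{thm:conj}. Let $v^\flat$ be the covector $g$-dual to $v$. For any metric $g_1$, the map $v\mapsto v^\flat/|v^\flat|_{g_1}$ identifies $M$ with the unit cotangent bundle of $g_1$. It pulls the canonical 1-form back to
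\[
\alpha_{g_1}=e^a\alpha,\qquad a(v)=-\log|v^\flat|_{g_1},
\]
and the Reeb flow of $\alpha_{g_1}$ is the geodesic flow of $g_1$. The function $a$ is even, and replacing $g_1$ by $e^{2\phi}g_1$ adds $\phi\circ\pr$ to it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), apply Theorem \ref{thm:conj} to this $a$ and to $\Lambda=\Lambda(\cH)$, and set $g'=e^{2\phi}g_1$. This metric is close to $g$, hence negatively curved. The Reeb field of a contact form at a point depends only on its 1-jet there, so the Reeb field of $\Psi^*\alpha_{g'}$ equals $X$ on $\Lambda$. Thus $\Psi$ takes each closed orbit in $\Lambda$ to a closed orbit of the geodesic flow of $g'$ with the same period. Since $\Psi$ is close to the identity, the two geodesics are freely homotopic.

For (2), let $\Lambda$ be the union of $\Lambda(\cH)$ and the orbits of all the $\gamma_i$, in both directions. This is still a proper subset. Take even functions $\chi_i$ equal to 1 near the two orbits of $\gamma_i$ and to 0 near the rest of $\Lambda$. Apply Theorem \ref{thm:conj} to $a=-\sum s_i\chi_i$, and set $g'=e^{2\phi}g$. For small $s$, the function $a\circ\Psi$ equals $-s_i$ near the orbits of $\gamma_i$ and vanishes near $\Lambda(\cH)$. So $\Psi^*\alpha_{g'}$ agrees to infinite order with $e^{s_i}\alpha$ along $\gamma_i$ and with $\alpha$ along $\Lambda(\cH)$. We conclude as before.
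\end{proof}

\subsection{Structure of the paper}
In Section \ref{sec:clusters}, we show that a cross-section of $\Lambda$ splits into well separated clusters at every scale (Lemma \ref{lem:clusters}). This is the only place where the proof of Theorem \ref{thm:conj} uses negative curvature.

In Section \ref{sec:multipliers}, we use the clusters to build functions that equal 1 on the cross-section, but have only high frequencies lying in a fixed cone (Lemma \ref{lem:mult}). This is the main step. The X-ray transforms of functions on a disk have their high frequencies essentially confined to a cone, and within a smaller cone they can be prescribed. Multiplying by our functions moves arbitrary data into that smaller cone without changing the data on $\Lambda$.

In Section \ref{sec:linear}, we use this to solve the linearized problem: along $\Lambda$, every even function on $M$ is cohomologous to a function on $S$ (Lemma \ref{lem:linear}).

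Section \ref{sec:NM} contains the Nash--Moser iteration that proves Theorem \ref{thm:conj}, and Section \ref{sec:threshold} contains the proof of Theorem \ref{thm:threshold}.

\subsection{Notation}
We write $|\cdot|_k$ for the $C^k$ norm. Constants $C$, $C_k$ may depend on $g$ and $\Lambda$ and may change from line to line. The letter $r$ denotes a positive integer, independent of $k$, that we increase finitely many times.

We use the following standard estimates without further comment \cite[Appendix A]{Ho76}. For $0\le j\le k$,
\[
|u|_j\le C_k|u|_0^{1-j/k}|u|_k^{j/k},\qquad |uv|_k\le C_k(|u|_k|v|_0+|u|_0|v|_k).
\]
If a map $\Theta$ is bounded in $C^1$, then $|u\circ\Theta|_k\le C_k(|u|_k+|u|_1|\Theta|_k)$. If $\Theta$ also has an inverse bounded in $C^1$, then $|\Theta^{-1}|_k\le C_k(1+|\Theta|_k)$.

Points of $\R^2$ are written $z=(\theta,p)$, with dual variables $(\nu,\xi)$. The \textbf{spectrum} of a bounded function on $\R^2$ is the support of its Fourier transform. We set $\tau(\theta,p)=(\theta+\pi,-p)$.

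\section{Lemmas about invariant sets}\label{sec:clusters}

The following notion is due to David and Semmes \cite{DS97}.

\begin{defi}
A metric space is \textbf{uniformly disconnected} if there is a $\delta\in(0,1)$ so that, for each $0<\rho\le1$, it can be partitioned into sets of diameter at most $\rho$ that lie at distance at least $\delta\rho$ from one another.
\end{defi}

Equivalently, every finite chain of points with steps shorter than $\delta\rho$ has diameter at most $\rho$. It is enough to check this for small $\rho$. For a compact set, it can be checked locally in bi-Lipschitz charts.

\begin{lem}\label{lem:clusters}
Let $\Lambda\subsetneq M$ be closed and flow invariant, and let $\Sigma\subset M$ be a smooth surface transverse to $X$. Then every compact subset of $\Sigma\cap\Lambda$ is uniformly disconnected.
\end{lem}

On a negatively curved surface, the weak stable and weak unstable foliations are $C^1$ \cite{HP75}. So near each point of $\Sigma$ there are $C^1$ coordinates, with values in $(-2,2)^2$, in which vertical segments lie in weak stable leaves and horizontal segments lie in weak unstable leaves. The next claim is the porosity argument of Dyatlov, Jin and Nonnenmacher \cite{DJ18,DJN22}.

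\begin{claim}\label{cla:strips}
There is a $c>0$ so that, for all small $\rho$, every interval $J\subset[-1,1]$ of length $\rho$ contains an interval $J_0$ of length $c\rho$ with $(J_0\times[-1,1])\cap\Lambda=\emptyset$.
\end{claim}
\begin{proof}
Choose a ball $B(v_0,3\epsilon)$ disjoint from $\Lambda$. Every strong unstable leaf is dense \cite[Theorem 15]{An67}. By compactness, there is an $L$ so that every strong unstable arc of length $L$ contains a subarc of length $\epsilon$ inside $B(v_0,2\epsilon)$.

Slide $J\times\{0\}$ along the flow, for time $O(\rho)$, onto a strong unstable arc $J'$. This is a uniformly bi-Lipschitz map. Choose $T$ so that $\Phi_TJ'$ has length $L$, and note that $T\to\infty$ as $\rho\to0$. The unstable Jacobian is H\"older continuous, so $\Phi_T$ has uniformly bounded distortion on $J'$. Hence a subarc $J_0'\subset J'$, corresponding to an interval $J_0\subset J$ of length $c\rho$, is mapped into $B(v_0,2\epsilon)$.

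Let $v\in J_0\times[-1,1]$. For some bounded $t$, the vector $\Phi_tv$ lies on the strong stable leaf of a point of $J_0'$, at bounded distance along that leaf. So $\Phi_{T+t}v\in B(v_0,3\epsilon)$ once $\rho$ is small. Therefore $v\notin\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clusters}]
Reversing time gives Claim \ref{cla:strips} for horizontal strips. So $[-1,1]^2$ is cut into rectangles with sides at most $3\rho$ by strips of width $c\rho$ that miss $\Lambda$. A chain in $\Lambda$ with steps shorter than $c\rho$ cannot cross a strip, so its diameter is at most $5\rho$.
\end{proof}

\section{Moving frequencies into a cone}\label{sec:multipliers}

\begin{lem}\label{lem:mult}
Let $E\subset\R^2$ be closed, $\tau$-invariant and uniformly disconnected. For each integer $j\ge0$, there is a smooth, real, $\tau$-invariant function $m_j$ such that
\begin{enumerate}
\item $m_j-1$ is flat on $E$;
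\item $|m_j|_k\le C_k2^{jk}$ for all $k$, with $C_k$ independent of $j$;
\item the spectrum of $m_j$ lies in $\{|\nu|\le|\xi|/2,\ |\xi|\ge2^{j+4}\}$.
\end{enumerate}
\end{lem}

We may assume that $E$ is non-empty. We first treat one cluster, then one scale, and then all scales at once. Set
\[
\Gamma=\{(\nu,\xi)\ |\ |\nu|<\xi/2,\ \xi>16\},
\]
and let $\cV$ be the space of complex functions whose Fourier transforms lie in $C_c^\infty(\Gamma)$. The first claim is a dual form of the microlocal Holmgren theorem \cite[Theorem 8.5.6]{Ho83}. We give a direct proof.

\begin{claim}\label{cla:onecluster}
Let $K\subset\R^2$ be compact, let $\delta>0$, and put $K^+=K\cup\{z\ |\ \dist(z,K)\ge\delta\}$. For every $\epsilon>0$, there is a $u\in\cV$ with
\[
|u(z)-1_K(z)|\le\epsilon(1+|z|)^{-3}\quad\text{for all }z\in K^+.
\]
\end{claim}
\begin{proof}
Let $\cB$ be the Banach space of continuous functions on $K^+$ that are $o(|z|^{-3})$ at infinity, with norm $\sup(1+|z|)^3|u(z)|$. It contains $1_K$. By the Hahn--Banach theorem, it is enough to show that a continuous functional $\mu$ on $\cB$ that vanishes on $\cV$ also vanishes on $1_K$. Consider
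\[
H(\lambda)=\mu(e^{i\lambda p}1_K).
\]
This is an entire function of exponential type that is bounded on $\R$.

For large $\lambda>0$, let $\chi_\lambda$ be the convolution of the Gaussian $\frac{\lambda}{2\pi}e^{-\lambda|z|^2/2}$ with the indicator function of the $\delta/2$-neighborhood of $K$. The tail bound for the Gaussian gives $\|\chi_\lambda-1_K\|_{\cB}=O(e^{-c\lambda})$ for some $c>0$.

The Fourier transform of $\chi_\lambda$ is $e^{-(\nu^2+\xi^2)/2\lambda}$ times a fixed function with bounded derivatives. Multiply it by a smooth cutoff at scale $\lambda$ that equals 1 on the ball of radius $\lambda/10$ and is supported in the ball of radius $\lambda/5$. The part removed, and its derivatives up to order 3, are $O(e^{-c\lambda})$ in $L^1$, after decreasing $c$. So the resulting function $\tilde\chi_\lambda$ also satisfies $\|\tilde\chi_\lambda-1_K\|_{\cB}=O(e^{-c\lambda})$. But $e^{i\lambda p}\tilde\chi_\lambda\in\cV$. Therefore $H(\lambda)=O(e^{-c\lambda})$ as $\lambda\to+\infty$, and so
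\[
\int_\R\frac{\log|H(\lambda)|}{1+\lambda^2}\,d\lambda=-\infty.
\]
For large $R$, the function $e^{iR\lambda}H(\lambda)$ is bounded and holomorphic in the upper half plane. This integral is finite for every such function that is not identically zero. Hence $\mu(1_K)=H(0)=0$.
\end{proof}

Let $d(z)=\dist(z,E)$.

\begin{claim}\label{cla:onescale}
There is a $c>0$ so that, for each integer $l\ge0$, there is a smooth function $u_l$ with compact spectrum in $2^l\Gamma$ that satisfies
\[
\Re u_l(z)\ge\tfrac12\quad\text{whenever }d(z)\le c2^{-l},
\]
and, for each multi-index $\beta$ of order $k$,
\[
|\partial^\beta u_l(z)|\le C_k2^{lk}(1+2^ld(z))^{-k-1}.
\]
The constants do not depend on $l$.
\end{claim}
\begin{proof}
After dilating by $2^l$, we may assume that $l=0$ and that $E$ is a union of clusters of diameter at most 1, at mutual distance at least $\delta$. We will use only $\delta$ to bound the constants.

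Put $c=\delta/20$. Replace each cluster by the union $K_n$ of those closed squares of the grid $c\mathbb{Z}^2$ that meet its closed $c$-neighborhood. The sets $K_n$ have diameter at most 2 and mutual distance at least $\delta/2$. Up to translation, they belong to a finite list that depends only on $\delta$. Write $K_n=z_n+K_n'$, where $K_n'$ is on this list and contains the origin. Since the points $z_n$ are $\delta/2$-separated,
\[
\sum_n(1+|z-z_n|)^{-3}\le C_0
\]
for all $z$, where $C_0$ depends only on $\delta$.

Apply Claim \ref{cla:onecluster} to each set on the list, with $\delta/2$ in place of $\delta$ and $\epsilon=1/(2C_0)$. Let $u_0$ be the sum over $n$ of the function for $K'_n$, translated by $z_n$. Then $|u_0-1|\le\frac12$ on every $K_n$. Only finitely many Schwartz functions are used, and $|z-z_n|\ge d(z)-1$ for all $n$. This gives the derivative bounds and the compactness of the spectrum.
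\end{proof}

The last step is modeled on Carleson's construction of holomorphic functions that vanish on a given boundary set \cite{Car52}.

\begin{proof}[Proof of Lemma \ref{lem:mult}]
For $z\notin E$, set
\[
U(z)=\sum_{l\ge j}(l-j+1)\,u_l(z).
\]
Let $n=n(z)$ be the number of $l\ge j$ with $d(z)\le c2^{-l}$. The first $n$ terms have real parts that add up to at least $n^2/4$. Since $d(z)>c2^{-j-n}$, the functions in the remaining terms satisfy
\[
|\partial^\beta u_l(z)|\le C_k2^{(j+n)k}\,2^{-(l-j-n)}\qquad(l\ge j+n,\ |\beta|=k).
\]
Hence the series converges smoothly off $E$, and
\[
\Re U\ge\frac{n^2}{4}-C(n+1),\qquad|\partial^\beta U|\le C_k(n+1)2^{(j+n)k}\quad(|\beta|=k\ge1).
\]
So $b=e^{-U}$ satisfies
\[
|\partial^\beta b|\le C_k2^{jk}(n+1)^k2^{nk}e^{-n^2/4+C(n+1)}\qquad(|\beta|=k\ge0).
\]
The right side is at most $C_k2^{jk}$, and it tends to zero faster than any power of $d(z)$ as $z$ approaches $E$. Thus $b$, extended by zero on $E$, is smooth and flat on $E$, with $|b|_k\le C_k2^{jk}$.

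Each partial sum $U_N$ of $U$ is a bounded function with compact spectrum in $2^j\overline\Gamma$. This set is closed under addition, so the power series of the exponential shows that $e^{-U_N}-1$ has spectrum in $2^j\overline\Gamma$. By the estimates above, the functions $e^{-U_N}$ are uniformly bounded and converge pointwise to $b$ on $\R^2$. So $b-1$ has spectrum in $2^j\overline\Gamma$ as well.

It follows that $m=1-\Re b$ satisfies (1), (2) and (3). These conditions are preserved by composition with $\tau$, by convex combinations, and by limits in $C^\infty_{loc}$. By the Arzel\`a--Ascoli theorem, a subsequence of the averages $\frac1N\sum_{n<N}m\circ\tau^n$ converges in $C^\infty_{loc}$. Its limit is the required $\tau$-invariant function $m_j$.
\end{proof}

\section{Solving the linear problem}\label{sec:linear}

From now on, $\Lambda$ is as in Theorem \ref{thm:conj}. That theorem is unaffected if we multiply $g$ by a constant. So we may assume that every ball of radius 20 is embedded, and that in normal coordinates on such a ball $g$ is as $C^{10}$-close to the Euclidean metric as we like.

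Fix a $\sigma$-invariant Riemannian metric on $M$. If $Y$ is a $C^1$-small, $\sigma$-invariant vector field, then $\Psi_Y(v)=\exp_vY(v)$ is a diffeomorphism of $M$ that commutes with $\sigma$. We write $\Pi=\pr\circ\Psi_Y$.

\begin{lem}\label{lem:linear}
There are $r$ and $\epsilon>0$ with the following property. If $|Y|_r\le\epsilon$, then every even $h\in C^\infty(M)$ can be written as
\[
h=f\circ\Pi+XG+b,
\]
where $f\in C^\infty(S)$, $G\in C^\infty(M)$ is odd, $b\in C^\infty(M)$ is even and flat on $\Lambda$, and
\[
|f|_k+|G|_k+|b|_k\le C_k\big(|h|_{k+r}+|Y|_{k+r}|h|_r\big)\quad\text{for all }k.
\]
\end{lem}

We solve this equation in flow boxes, up to a small error, in Claims \ref{cla:parametrix} and \ref{cla:local}. We then remove the error with a Neumann series. Throughout, $|Y|_r$ is assumed to be small.

\subsection{Flow boxes}
Fix $o\in S$ and normal coordinates $x$ centered at $o$. Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$. Parallel transport $e_\theta$ along the radial geodesic to the point $pe_\theta^\perp$, apply $\Phi_t$, and call the resulting vector $(\theta,p,t)$. For $\theta\in\R/2\pi\mathbb{Z}$ and $|p|,|t|<10$, these are coordinates on an open set $V\subset M$, in which
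\[
X=\partial_t,\qquad\sigma(\theta,p,t)=(\theta+\pi,-p,-t).
\]
If $h$ is even and compactly supported in $V$, then $Ih=\int h\,dt$ is a $\tau$-invariant function on $\R^2$.

In the Euclidean case with $Y=0$, we have $\Pi(\theta,p,t)=pe_\theta^\perp+te_\theta$. In general, $\Pi$ is a small perturbation of this map. So the preimage in $M$ of the disk $\{|x|\le5\}$ lies in $\{|p|,|t|\le5.5\}$. Also, for $|x|\le9$ and each $\theta$, the equation $\Pi(\theta,p,t)=x$ has a unique solution
\[
(p,t)=(P(x,\theta),T(x,\theta)).
\]
Both $P$ and $T$ change sign when $\theta$ is replaced by $\theta+\pi$.

For $|p|,|t|\le6$ and $|s|\le5/2$, define $Q$ by
\begin{equation}\label{eq:Q}
P(\Pi(\theta,p,t),\theta+s)=p+s\,Q(\theta,p,t,s).
\end{equation}
The left side equals $p$ when $s=0$, so $Q$ is smooth. In the Euclidean case the left side is $p\cos s-t\sin s$. Hence $\partial_tQ$ is close to $-\frac{\sin s}{s}$, and is bounded away from zero. The functions $P$, $T$ and $Q$ have $C^k$ norms at most $C_k(1+|Y|_{k+r})$.

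Fix a smooth even function $\chi$ on $\R$ that equals 1 on $[-2,2]$ and is supported in $[-3,3]$. The next claim is a version of filtered back projection for generalized Radon transforms; compare \cite{Be84}. We give the proof because we need to control the dependence on $Y$.

\begin{claim}\label{cla:parametrix}
Let $\lambda$ be large enough, and let $\psi$ be a bounded, real, $\tau$-invariant function with spectrum in
\[
\{|\nu|\le|\xi|,\ \lambda/2\le|(\nu,\xi)|\le2\lambda\}.
\]
Then there is a function $B\psi\in C^\infty(S)$, supported in $\{|x|\le5\}$ and linear in $\psi$, such that
\begin{align*}
|B\psi|_k&\le C_k\lambda^2\,(\lambda^k+|Y|_{k+r})\,|\psi|_0,\\
|I((B\psi)\circ\Pi)-\chi(p)\psi|_k&\le C_k\lambda^{-1/2}(\lambda^k+|Y|_{k+r})\,|\psi|_0.
\end{align*}
\end{claim}
\begin{proof}
Choose a smooth even function $\omega$, supported in $[-2,2]$, with $\sum_n\omega(s+n\pi)=1$. Note that $\omega(0)=1$. For a smooth weight $U(\theta,p,s,q)$ that vanishes unless $(s,q)$ lies in a fixed compact set, write
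\[
N_U\zeta(\theta,p)=\iint U(\theta,p,s,q)\,\zeta(\theta+s,p+sq)\,dq\,ds.
\]

First consider $U_0=\omega(s)\chi(q)$. The operator $N_{U_0}$ is the Fourier multiplier with symbol
\[
n(\nu,\xi)=\iint\omega(s)\chi(q)e^{is(\nu+q\xi)}\,dq\,ds=\frac1{|\xi|}\int\chi\Big(\frac{y-\nu}{\xi}\Big)\check\omega(y)\,dy,
\]
where $\check\omega(y)=\int\omega(s)e^{isy}ds$ is a Schwartz function with integral $2\pi$. The symbol $n$ is real and even in each variable. If $|\nu|\le\frac32|\xi|$, then the factor $\chi$ in the last integral equals 1 for $|y|\le|\xi|/2$. So on this cone, $|\xi|\,n-2\pi$ and its derivatives decay rapidly. In particular, $1/n$ is a symbol of order 1 there for large $|\xi|$.

We can therefore apply the multipliers $1/n$ and $-1/(\xi^2n)$ to $\psi$. This gives real, $\tau$-invariant functions $\psi_1$ and $\psi_2$ with
\begin{equation}\label{eq:psi12}
\begin{gathered}
N_{U_0}\psi_1=\psi,\qquad\partial_p^2\psi_2=\psi_1,\\
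|\psi_1|_k\le C_k\lambda^{k+1}|\psi|_0,\qquad|\psi_2|_k\le C_k\lambda^{k-1}|\psi|_0.
\end{gathered}
\end{equation}

Next, define a weight
\[
w(x,\theta)=\chi(P)\,\chi(\partial_\theta P)\,|\partial_tQ(\theta,P,T,0)|,
\]
where $P$ and $T$ are evaluated at $(x,\theta)$. Since $P^2+(\partial_\theta P)^2$ is close to $|x|^2$, this extends by zero to a smooth function supported in $\{|x|\le5\}$. It is $\pi$-periodic in $\theta$, because $Q(\theta+\pi,-p,-t,s)=-Q(\theta,p,t,s)$. Set
\[
B\psi(x)=\int_0^\pi w(x,\theta')\,\psi_1(\theta',P(x,\theta'))\,d\theta'.
\]
The first estimate of the claim follows from \eqref{eq:psi12} and the bounds for products and compositions.

The integrand is $\pi$-periodic. So for any $\theta$, we may put $\theta'=\theta+s$ and integrate against $\omega(s)\,ds$ instead. Now take $x=\Pi(\theta,p,t)$, integrate in $t$, and change variables from $t$ to $q=Q(\theta,p,t,s)$. By \eqref{eq:Q},
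\[
I((B\psi)\circ\Pi)=N_W\psi_1,\qquad W=\frac{\omega(s)\,w(\Pi(\theta,p,t),\theta+s)}{|\partial_tQ(\theta,p,t,s)|}.
\]
Here $W$ is regarded as a function of $(\theta,p,s,q)$ and extended smoothly by zero. When $s=0$, we have $P(x,\theta)=p$ and $\partial_\theta P(x,\theta)=q$. So our choice of $w$ gives $W(\theta,p,0,q)=\chi(p)\chi(q)$. Therefore
\[
W=\chi(p)U_0+sW_1,
\]
where $W_1$ is smooth and supported in a fixed compact range of $(p,s,q)$.

The first term contributes $\chi(p)\psi$. For the second, we use the identity
\begin{equation}\label{eq:parts}
s\,(\partial_p\zeta)(\theta+s,p+sq)=\partial_q\big[\zeta(\theta+s,p+sq)\big].
\end{equation}
Integrating by parts in $q$, we get
\[
I((B\psi)\circ\Pi)-\chi(p)\psi=N_U(\partial_p\psi_2),\qquad U=-\partial_qW_1.
\]
After increasing $r$, we have $|U|_{k+1}\le C_k(1+|Y|_{k+r})$.

For any weight $U'$ with the same support, we can bound $N_{U'}(\partial_p\zeta)$ directly where $|s|\le\lambda^{-1/2}$, and use \eqref{eq:parts} once more where $|s|>\lambda^{-1/2}$. This gives
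\[
|N_{U'}(\partial_p\zeta)|_0\le C|U'|_1\big(\lambda^{-1/2}|\partial_p\zeta|_0+\lambda^{1/2}|\zeta|_0\big).
\]
Derivatives of $N_U\zeta$ in $(\theta,p)$ fall on $U$ or on $\zeta$ by the Leibniz rule. So by \eqref{eq:psi12} and interpolation,
\begin{align*}
|N_U(\partial_p\psi_2)|_k&\le C_k\lambda^{-1/2}\sum_{j=0}^k\lambda^j|U|_{k-j+1}|\psi|_0\\
&\le C_k\lambda^{-1/2}\big(\lambda^k|U|_1+|U|_{k+1}\big)|\psi|_0.
\end{align*}
This is the second estimate.
\end{proof}

\subsection{Arbitrary data}
Let
\[
E=\{(\theta,p)\in\R^2\ |\ |p|\le4,\ (\theta,p,0)\in\Lambda\}.
\]
This set is closed and $\tau$-invariant. It is uniformly disconnected by Lemma \ref{lem:clusters}, because the property passes from the cylinder to its universal cover. Let $m_j$ be the functions given by Lemma \ref{lem:mult}.

\begin{claim}\label{cla:local}
Fix a large integer $j_0$. Every smooth, real, $\tau$-invariant function $\psi$ supported in $\{|p|\le2\}$ can be written as
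\[
\psi=I(f\circ\Pi)+b-e,
\]
where $f$, $b$ and $e$ are smooth and depend linearly on $\psi$. The function $f$ is supported in $\{|x|\le5\}$. The functions $b$ and $e$ are $\tau$-invariant and supported in $\{|p|\le3\}$ and $\{|p|\le6\}$, respectively, and $b$ is flat on $E$. For all $k$ and all $\eta>0$,
\begin{align*}
|f|_k+|b|_k&\le C_{k,j_0}\big(|\psi|_{k+3}+|Y|_{k+r}|\psi|_3\big),\\
|e|_k&\le\eta|\psi|_k+C_{k,\eta,j_0}(1+|Y|_{k+r})|\psi|_0,\\
|e|_0&\le C2^{-j_0/2}|\psi|_0,
\end{align*}
where the last constant does not depend on $j_0$.
\end{claim}
\begin{proof}
Let $\Delta_l$ be radial Littlewood--Paley operators, with $\Delta_l$ localizing to frequencies between $2^{l-1}$ and $2^{l+1}$. Write $\psi=\sum_{j\ge j_0}\psi^j$, where $\psi^j=\Delta_j\psi$ for $j>j_0$, and $\psi^{j_0}$ collects all the lower frequencies. Each $\psi^j$ is real and $\tau$-invariant, with spectrum in the ball of radius $2^{j+1}$. Moreover,
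\begin{equation}\label{eq:LP}
|\psi^j|_0\le C|\psi|_0\quad(j\ge j_0),\qquad|\psi^j|_0\le C_k2^{-jk}|\psi|_k\quad(j>j_0).
\end{equation}

By Lemma \ref{lem:mult}(3), the spectrum of $m_j\psi^j$ lies in $\{|\nu|\le|\xi|,\ |\xi|\ge2^{j+3}\}$. By Lemma \ref{lem:mult}(2) and Bernstein's inequality, $|m_j\psi^j|_N\le C_N2^{jN}|\psi^j|_0$ for every $N$. Therefore
\[
m_j\psi^j=\sum_{l\ge j}\Delta_l(m_j\psi^j),\qquad|\Delta_l(m_j\psi^j)|_0\le C_N2^{-N(l-j)}|\psi^j|_0,
\]
and Claim \ref{cla:parametrix} applies to each term with $\lambda=2^l$. Define
\begin{gather*}
f=\sum_{l\ge j\ge j_0}B\Delta_l(m_j\psi^j),\qquad b=\chi(p)\sum_{j\ge j_0}(1-m_j)\psi^j,\\
e=I(f\circ\Pi)-\chi(p)\sum_{j\ge j_0}m_j\psi^j.
\end{gather*}
Then $I(f\circ\Pi)+b-e=\chi(p)\psi=\psi$. Summing over $l$ first, we get
\begin{align*}
|f|_k+|b|_k&\le C_k\sum_{j\ge j_0}2^{2j}\big(2^{jk}+|Y|_{k+r}\big)|\psi^j|_0,\\
|e|_k&\le C_k\sum_{j\ge j_0}2^{-j/2}\big(2^{jk}+|Y|_{k+r}\big)|\psi^j|_0,
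\end{align*}
with constants independent of $j_0$. By \eqref{eq:LP}, all the series converge in every $C^k$. So $b$ is flat on $E$, since each of its terms is.

The first and third estimates of the claim also follow from \eqref{eq:LP}. For the second, split the last sum at an index $J>j_0$. Use the second bound of \eqref{eq:LP} for the terms $2^{j(k-1/2)}|\psi^j|_0$ with $j>J$, and the first bound for all other terms. This gives
\[
|e|_k\le C_k2^{-J/2}|\psi|_k+C_k\big(2^{Jk}+|Y|_{k+r}\big)|\psi|_0,
\]
and we take $J$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Take a finite partition of unity $\{\rho_i\}$ on $S$, with $\rho_i$ supported in the unit ball about a point $o_i$. Given an even function $h$, work in the flow box of $o_i$. There, $h_i=(\rho_i\circ\pr)h$ is supported in $\{|p|,|t|\le2\}$. Apply Claim \ref{cla:local} to $Ih_i$ to get $f_i$, $b_i$ and $e_i$.

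Let $\beta(t)$ be a smooth even function of integral 1 supported in $[-1,1]$. The function
\[
H_i=h_i-f_i\circ\Pi-\beta(t)b_i+\beta(t)e_i
\]
is even, is supported in $\{|p|,|t|\le6\}$, and has $IH_i=0$. So $G_i=\int_{-10}^tH_i\,dt'$ is an odd function supported in the same box, and $XG_i=H_i$. Also, $\beta(t)b_i$ is flat on $\Lambda$, because $\Lambda$ is flow invariant. Summing over $i$, we get
\begin{equation}\label{eq:approx}
h+\cE h=\Big(\sum_if_i\Big)\circ\Pi+X\Big(\sum_iG_i\Big)+\sum_i\beta(t)b_i,
\end{equation}
where $\cE h=\sum_i\beta(t)e_i$ defines a linear operator on even functions.

Choose $j_0$ large, and then choose $\eta$ small depending on $k$. By Claim \ref{cla:local},
\[
|\cE h|_0\le\tfrac12|h|_0,\qquad|\cE h|_k\le\tfrac12|h|_k+C_k(1+|Y|_{k+r})|h|_0.
\]
By induction,
\[
|\cE^nh|_k\le2^{-n}|h|_k+n2^{1-n}C_k(1+|Y|_{k+r})|h|_0.
\]
Thus $h'=\sum_{n\ge0}(-\cE)^nh$ converges in every $C^k$. It satisfies $h'+\cE h'=h$ and $|h'|_k\le C_k(|h|_k+|Y|_{k+r}|h|_0)$. Now apply \eqref{eq:approx} to $h'$. The estimates of Claim \ref{cla:local} give those of the lemma, after we increase $r$.
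\end{proof}

\section{Smooth conjugacy}\label{sec:NM}

We use a Nash--Moser scheme with a right inverse that is exact up to a quadratic error, as in \cite{Ha82}. The form of the iteration follows \cite{SR89}. Combining such a scheme with the inversion of a Radon transform goes back to Guillemin's construction of Zoll metrics \cite{Gu76}; see also \cite{AMN21,ABB23}.

Let $\mathbb{E}$ be the space of triples $u=(\phi,Y,\kappa)$, where $\phi\in C^\infty(S)$, $Y$ is a smooth $\sigma$-invariant vector field on $M$, and $\kappa$ is a smooth odd 1-form that is flat on $\Lambda$. This space is complete in the $C^\infty$ topology. Given an even function $a$, put
\[
A(u)=\Psi_Y^*\big(e^{a+\phi\circ\pr}\alpha\big)-\alpha-\kappa.
\]
This is an odd 1-form, and we want to solve $A(u)=0$.

\begin{claim}\label{cla:smoothing}
There are linear operators $S_\lambda:\mathbb{E}\to\mathbb{E}$, for $\lambda\ge1$, such that for all $k\le l$,
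\[
|S_\lambda u|_l\le C_l\lambda^{l-k}|u|_k,\qquad|u-S_\lambda u|_k\le C_l\lambda^{k-l}|u|_l.
\]
\end{claim}
\begin{proof}
Smoothing operators $S_\lambda^0$ with these properties exist on sections of any vector bundle over a closed manifold. Averaging makes them commute with $\sigma$. We use them for $\phi$ and $Y$.

For $\kappa$, use $\chi_\lambda S^0_\lambda\kappa$. Here $\chi_\lambda$ is an even function that vanishes within distance $1/\lambda$ of $\Lambda$, equals 1 beyond distance $3/\lambda$, and has $|\chi_\lambda|_j\le C_j\lambda^j$. Within distance $3/\lambda$ of $\Lambda$, Taylor's theorem bounds the derivatives of $\kappa$ of order $j\le k$ by $C_k\lambda^{j-k}|\kappa|_k$. By the two estimates for $S^0_\lambda$, the derivatives of $S^0_\lambda\kappa$ of every order $j$ are bounded there by $C_{j,k}\lambda^{j-k}|\kappa|_k$. Hence
\[
|(1-\chi_\lambda)S^0_\lambda\kappa|_j\le C_{j,k}\lambda^{j-k}|\kappa|_k\quad\text{for all }j,k,
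\]
and both estimates survive the cutoff.
\end{proof}

\begin{claim}\label{cla:newton}
There are $r$ and $\epsilon\in(0,1)$ so that the following hold whenever $|u|_r\le\epsilon$ and $|a|_r\le1$.
\begin{enumerate}
\item $|A(u)|_k\le C_k(1+|u|_{k+r}+|a|_{k+r})$ for all $k$.
\item $|DA(u)w|_0\le C|w|_r$ and $|D^2A(u)(w,w)|_0\le C|w|_r^2$ for all $w\in\mathbb{E}$.
\item There is a $w\in\mathbb{E}$ such that, for all $k$,
\begin{gather*}
|w|_k\le C_k\big(|A(u)|_{k+r}+|u|_{k+r}|A(u)|_r\big),\\
|A(u)+DA(u)w|_0\le C|A(u)|_r|w|_r.
\end{gather*}
\end{enumerate}
\end{claim}
\begin{proof}
Parts (1) and (2) follow from the estimates for products and compositions.

For (3), write $A=A(u)$ and $w=(f,\dot Y,\dot\kappa)$. Define a vector field $Z$ by
\[
\frac{d}{ds}\Big|_{s=0}\Psi_{Y+s\dot Y}=d\Psi_Y(Z).
\]
The map $\dot Y\mapsto Z$ is a pointwise linear isomorphism that depends smoothly on the 1-jet of $Y$ and preserves $\sigma$-invariance. So we may choose $Z$ instead of $\dot Y$. Since $\Psi_Y^*(e^{a+\phi\circ\pr}\alpha)=\alpha+\kappa+A$, we have
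\begin{equation}\label{eq:DA}
DA(u)w=(f\circ\Pi+\cL_Z)(\alpha+\kappa+A)-\dot\kappa,
\end{equation}
where $\cL_Z$ is the Lie derivative.

The function $A(X)$ is even. By Lemma \ref{lem:linear}, we can write
\[
-A(X)=f\circ\Pi+XG+b.
\]
Then the odd 1-form $-A-(f\circ\Pi)\alpha-dG-b\alpha$ vanishes on $X$. As $\alpha$ is a contact form with Reeb field $X$, this 1-form equals $\iota_{Z'}d\alpha$ for a unique vector field $Z'$ in $\ker\alpha$. The field $Z=GX+Z'$ is $\sigma$-invariant, and Cartan's formula gives
\[
(f\circ\Pi+\cL_Z)\alpha=-A-b\alpha.
\]
Finally, set $\dot\kappa=(f\circ\Pi+\cL_Z)\kappa-b\alpha$. This form is odd and flat on $\Lambda$, so $w\in\mathbb{E}$. By \eqref{eq:DA},
\[
A+DA(u)w=(f\circ\Pi+\cL_Z)A.
\]
This gives the second estimate. The first follows from Lemma \ref{lem:linear} and the formulas for $Z$ and $\dot\kappa$, after increasing $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
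We may assume that $a\ne0$. Put
\[
\lambda_0=\frac1{|A(0)|_0}=\frac1{|(e^a-1)\alpha|_0},\qquad\lambda_{n+1}=\lambda_n^{3/2},
\]
so that $\lambda_0\to\infty$ as $a\to0$. Assume that $\lambda_0\ge2$ and $|a|_{2r}\le1$. Starting from $u_0=0$, define
\[
u_{n+1}=u_n+S_{\lambda_n}w_n,
\]
where $w_n$ is given by Claim \ref{cla:newton}(3) at $u_n$. We will show by induction that, if $a$ is small enough, then
\begin{equation}\label{eq:induct}
|u_n|_{2r}\le\epsilon,\qquad|A(u_n)|_0\le\lambda_n^{-1}.
\end{equation}
This holds for $n=0$. Suppose it holds for all indices up to $n$. None of the constants below depend on $n$ or $a$.

We first bound the high norms. Let $k\ge2r$, and put $M_k=1+|a|_k$. For $m\le n$, Claim \ref{cla:newton} gives $|A(u_m)|_r\le C$ and
\[
|A(u_m)|_{k-r}+|w_m|_{k-2r}\le C_k(M_k+|u_m|_k).
\]
So by Claim \ref{cla:smoothing},
\[
M_k+|u_{m+1}|_k\le C_k\lambda_m^{2r}(M_k+|u_m|_k).
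\]
The product $\lambda_0\cdots\lambda_{n-1}$ is at most $\lambda_n^2$, and $C_k^n/\lambda_n$ is bounded in $n$. Hence
\begin{equation}\label{eq:high}
|u_n|_k+|A(u_n)|_{k-r}+|w_n|_{k-2r}\le C_kM_k\lambda_n^{5r}.
\end{equation}

The exponent $5r$ does not depend on $k$. So interpolating between \eqref{eq:induct} and \eqref{eq:high}, with $k$ large in terms of $j$, gives $|A(u_n)|_j\le C_jM_k\lambda_n^{-7/8}$. Since $|w_n|_0\le C|A(u_n)|_r$, we can then interpolate for $w_n$ in the same way. We get a non-decreasing function $k(j)\ge 2r$ such that
\begin{equation}\label{eq:middle}
|A(u_n)|_j+|w_n|_j\le C_jM_{k(j)}\lambda_n^{-4/5}\quad\text{for all }j.
\end{equation}
The same bound holds at all earlier indices.

Now assume also that $|a|_k\le1$ for $k=\max\{k(2r),8r+2\}$. Then
\[
|u_{n+1}|_{2r}\le C\sum_{m\le n}\lambda_m^{-4/5}\le\epsilon
\]
if $\lambda_0$ is large. So we can apply Taylor's formula on the segment from $u_n$ to $u_{n+1}$. Using Claims \ref{cla:smoothing} and \ref{cla:newton}, and then \eqref{eq:middle} and \eqref{eq:high}, we get
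\begin{align*}
|A(u_{n+1})|_0&\le|A(u_n)+DA(u_n)w_n|_0+C|w_n-S_{\lambda_n}w_n|_r+C|S_{\lambda_n}w_n|_r^2\\
&\le C\lambda_n^{-8/5}+C\lambda_n^{-5r-2}|w_n|_{6r+2}\\
&\le C\lambda_n^{-8/5}.
\end{align*}
This is at most $\lambda_n^{-3/2}=\lambda_{n+1}^{-1}$ if $\lambda_0$ is large, which completes the induction.

By \eqref{eq:middle}, the sequence $u_n$ converges in every $C^j$ to some $u=(\phi,Y,\kappa)\in\mathbb{E}$, and $A(u)=0$. In other words, $\Psi_Y^*(e^{a+\phi\circ\pr}\alpha)-\alpha=\kappa$ is flat on $\Lambda$. Moreover, $|u|_j\le C_jM_{k(j)}\lambda_0^{-4/5}$, which tends to zero for each $j$ as $a\to0$.
\end{proof}

\section{Self-intersection number}\label{sec:threshold}

Lenzhen and Souto studied the closure of $\cC(F)$ for hyperbolic metrics, and found that its behavior changes when $F$ passes through linear growth \cite{LS15}. The following claim is in the spirit of their results. We include a proof that covers linear $F$ and non-filling curves at the same time.

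For closed geodesics $\gamma$ and $c$, let $\#(\gamma,c)$ be the number of pairs of parameters at which they cross transversely. Then $\#(\gamma,\gamma)\le2\,i(\gamma,\gamma)$. For $K>0$, let $\cH_K$ be the set of $\gamma\in\cC$ such that
\[
\#(\gamma,c)\le K\ell_g(c)\quad\text{for some closed geodesic }c.
\]

\begin{claim}\label{cla:notdense}
The set $\cH_K$ is not dense.
\end{claim}
\begin{proof}
Fix a primitive closed geodesic $\beta$ that cuts $S$ into disks. Every complete geodesic, including $\beta$ itself, crosses $\beta$ transversely. By compactness of $M$, there are $L$ and $\theta_0>0$ so that every geodesic segment of length $L$ crosses $\beta$ at an angle of at least $\theta_0$, at a point at distance at least 1 from its ends.

Fix an integer $N>KL$, and put $L'=(N+2)\ell_g(\beta)+2$. A geodesic arc of length $L'$ that stays close enough to $\beta$ in the $C^1$ sense crosses every geodesic segment of length $L$ at least $N$ times. There is a non-empty open set $U\subset M$ so that every geodesic passing through $U$ contains such an arc.

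Suppose $\gamma$ passes through $U$ and has length greater than $L'$. Let $c$ be any closed geodesic, and cut $c^n$ into segments of length $L$. We get
\[
n\,\#(\gamma,c)\ge N\lfloor n\ell_g(c)/L\rfloor.
\]
Letting $n\to\infty$ gives $\#(\gamma,c)>K\ell_g(c)$, so $\gamma\notin\cH_K$. Thus only finitely many geodesics of $\cH_K$ pass through $U$, and they cannot be dense in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
A non-filling geodesic has no transverse crossing with some simple closed geodesic, so it lies in $\cH_1$. If $\limsup F(l)/l<\infty$, then taking $c=\gamma$ shows that $\cC(F)\subset\cH_K$ for some $K$. By Claim \ref{cla:notdense} and Theorem \ref{thm:main}, neither of these sets is spectrally rigid.

Now suppose that $F(l_k)/l_k\to\infty$ for some sequence $l_k\to\infty$. Let $g_1$ and $g_2$ be negatively curved metrics such that $D=\ell_{g_1}-\ell_{g_2}$ vanishes on $\cC(F)$. Let $x\in\pi_1(S)$ be non-trivial, and choose $y\in\pi_1(S)$ that represents a simple closed curve and does not commute with $x$. The axes of $x$ and $y$ have no common endpoint. So by thinness of triangles, for each $g_*\in\{g,g_1,g_2\}$,
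\begin{equation}\label{eq:additive}
\ell_{g_*}(x^my^n)=m\,\ell_{g_*}(x)+n\,\ell_{g_*}(y)+O(1),
\end{equation}
uniformly over all large $m$ and $n$.

Fix a large $m$. We can draw $x^my^n$ as an arc that spirals $n$ times around an annulus about $y$, followed by an arc that does not depend on $n$. So $x^my^n$ has at most $C_mn$ self-intersections. Let $n_k=\lceil2l_k/\ell_g(y)\rceil$. For large $k$, we have $\ell_g(x^my^{n_k})\ge l_k$ and $C_mn_k\le F(l_k)$. Since $F$ is non-decreasing, $x^my^{n_k}\in\cC(F)$. By \eqref{eq:additive},
\[
|mD(x)+n_kD(y)|\le C
\]
for all large $k$, where $C$ does not depend on $m$. Letting $k\to\infty$ gives $D(y)=0$. Letting $m\to\infty$ then gives $D(x)=0$. As $x$ was arbitrary, $\cC(F)$ is spectrally rigid.
\end{proof}

\begin{thebibliography}{AMN21}

\bibitem[AMN21]{AMN21} L. Ambrozio, F. C. Marques and A. Neves, \emph{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, arXiv:2112.01448.

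\bibitem[An67]{An67} D. V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Proc. Steklov Inst. Math. 90 (1967).

\bibitem[ABB23]{ABB23} L. Asselle, G. Benedetti and M. Berti, \emph{Zoll magnetic systems on the two-torus: a Nash--Moser construction}, arXiv:2304.02765.

\bibitem[Be84]{Be84} G. Beylkin, \emph{The inversion problem and applications of the generalized Radon transform}, Comm. Pure Appl. Math. 37 (1984), 579--599.

\bibitem[BS85]{BS85} J. S. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985), 217--225.

\bibitem[Ca23]{Ca23} S. Cantrell, \emph{Sparse spectrally rigid sets for negatively curved manifolds}, arXiv:2310.16545.

\bibitem[Ca26]{Ca26} S. Cantrell, \emph{Quantitative spectral rigidity for negatively curved manifolds and Outer Space}, arXiv:2611.00285.

\bibitem[CR23]{CR23} S. Cantrell and E. Reyes, \emph{Marked length spectrum rigidity from rigidity on subsets}, arXiv:2304.13209.

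\bibitem[Car52]{Car52} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. 87 (1952), 325--345.

\bibitem[Cr90]{Cr90} C. B. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem[DS97]{DS97} G. David and S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.

\bibitem[DLR10]{DLR10} M. Duchin, C. J. Leininger and K. Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010), 231--277.

\bibitem[DJ18]{DJ18} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018), 297--339.

\bibitem[DJN22]{DJN22} S. Dyatlov, L. Jin and S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022), 361--465.

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz, \emph{Abelian Livshits theorems and geometric applications}, in: A Vision for Dynamics in the 21st Century, Cambridge University Press, 2024.

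\bibitem[Gu76]{Gu76} V. Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. 22 (1976), 85--119.

\bibitem[Ha82]{Ha82} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

\bibitem[Hao]{Hao} Y. Hao, \emph{Marked length pattern rigidity for arithmetic manifolds}, preprint.

\bibitem[HP75]{HP75} M. W. Hirsch and C. C. Pugh, \emph{Smoothness of horocycle foliations}, J. Differential Geom. 10 (1975), 225--238.

\bibitem[Ho76]{Ho76} L. H\"ormander, \emph{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976), 1--52.

\bibitem[Ho83]{Ho83} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[LS15]{LS15} A. Lenzhen and J. Souto, \emph{Variations on a theorem of Birman and Series}, arXiv:1512.04360.

\bibitem[Ot90]{Ot90} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990), 151--162.

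\bibitem[SR89]{SR89} X. Saint Raymond, \emph{A simple Nash--Moser implicit function theorem}, Enseign. Math. 35 (1989), 217--226.

\bibitem[Sap16]{Sap16} J. Sapir, \emph{A Birman--Series type result for geodesics with infinitely many self-intersections}, arXiv:1609.00428.

\bibitem[Saw20]{Saw20} N. Sawyer, \emph{Partial marked length spectrum rigidity of negatively curved surfaces}, Ph.D. thesis, Wesleyan University, 2020.

\end{thebibliography}

\end{document}
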